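# Quillen complexes of coprime extensions: the Cohen–Macaulay property, Aschbacher's conjecture, and vanishing Euler characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let an elementary abelian $p$-group $A$ act on a finite $p'$-group $K$. Quillen proved that $\mathcal A_p(K\rtimes A)$ is Cohen–Macaulay when $K$ is solvable, and asked about arbitrary $K$. We prove that it is always Cohen–Macaulay over $\mathbb Q$. We prove Aschbacher's conjecture that it is simply connected when $A$ has rank at least 3, and we prove the homotopy Cohen–Macaulay property outside one family involving field automorphisms. We also disprove the Euler characteristic form of Quillen's conjecture at every prime.

## 1. Introduction

For a finite group $G$, let $\mathcal A_p(G)$ be the poset of its nontrivial elementary abelian $p$-subgroups. Throughout, $A$ is an elementary abelian $p$-group of rank $r$ acting on a finite $p'$-group $K$, and
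$$X=X(K,A)=\mathcal A_p(K\rtimes A).$$
This poset has dimension $r-1$. A pure complex is *homotopy Cohen–Macaulay* if it and all its links are $(d-1)$-connected, where $d$ is the dimension of the complex in question. It is *Cohen–Macaulay over $\mathbb Q$* if the corresponding rational homology groups vanish.

### Previous results

Quillen [Q, Theorem 11.2] proved that $X$ is homotopy Cohen–Macaulay when $K$ is solvable. From this he deduced, for solvable $G$, his conjecture that $\mathcal A_p(G)$ is not contractible if $O_p(G)=1$. He asked whether the solvability of $K$ is needed [Q, §12].

Nonvanishing of homology is now well understood. For faithful actions, the top homology of $X$ is nonzero by an argument of Alperin (see [Sm, Theorem 8.2.12]), and Díaz Ramos [D1] constructed explicit cycles. Quillen's conjecture holds at odd primes by [ASm], [PS] and [D2], and a proof at all primes is announced in [O].

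Much less was known about vanishing below the top degree. The first nontrivial case is Aschbacher's conjecture [A1]: $X$ is simply connected if $r\ge3$, the action is faithful, and $K$ is the direct product of the $A$-conjugates of a simple group $L$. Aschbacher treated the alternating groups, the Mathieu groups, $L_2(2^n)$, and the groups of Lie rank at least 2. The Lyons group and many groups of Lie rank one were treated in [ASe] and [Se]. The conjecture remains a hypothesis in the main theorem of Minian and Piterman [MP]. I know of no general vanishing theorem in higher degrees.

A further strengthening of Quillen's conjecture asks whether $O_p(G)=1$ forces $\tilde\chi(\mathcal A_p(G))\neq0$; see [P]. This holds for $p$-solvable groups with abelian Sylow $p$-subgroups [HI] and for many almost simple groups [P].

### New results

For an elementary abelian $p$-group $B$ of rank $k$, put $\mu(B)=(-1)^kp^{k(k-1)/2}$.

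**Theorem A.** *For every $K$ and $A$, the poset $X(K,A)$ is Cohen–Macaulay over $\mathbb Q$. Its reduced rational homology is concentrated in degree $r-1$, where it has dimension*
$$\beta(K,A)=(-1)^r\sum_{B\le A}\mu(B)\,|K:C_K(B)|.$$

**Theorem B.** *If $r\ge3$, then $X(K,A)$ is simply connected. In particular, Aschbacher's conjecture is true.*

Call a chief factor $L^m$ of $K\rtimes A$, with $L$ nonabelian simple, *exceptional* if $m\ge p^3$ and $N_A(L)$ acts nontrivially on $L$. In that case $L$ is of Lie type and $N_A(L)$ induces field automorphisms.

**Theorem C.** *If there is no exceptional chief factor, then $X(K,A)$ is homotopy Cohen–Macaulay.*

**Theorem D.** *For every prime $p$ there are infinitely many finite solvable groups $G$ with $O_p(G)=1$ and $\tilde\chi(\mathcal A_p(G))=0$. For $p=2$ there is one of order $42336$.*

I do not prove the homotopy statement when exceptional factors are present. In that case Theorems A and B show that $X$ is simply connected and that its reduced integral homology below the top degree is finite.

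Theorems A and B have consequences for all finite groups. The first corollary removes the solvability hypothesis from the rational form of the Pulkus–Welker formula [PW]. Write $\tilde b_i$ for reduced Betti numbers, with $\tilde b_{-1}(\emptyset)=1$.

**Corollary 1.** *Let $N$ be a normal $p'$-subgroup of a finite group $G$. Then*
$$\tilde b_i(\mathcal A_p(G))=\sum_{\bar E}\beta(N,E)\;\tilde b_{i-\operatorname{rk}E}\big(\mathcal A_p(G/N)_{>\bar E}\big).$$
*Here $\bar E$ runs over the elementary abelian $p$-subgroups of $G/N$, including $1$, and $E$ is a $p$-subgroup of $G$ lifting $\bar E$.*

The second corollary is the main theorem of [MP], which Theorem B makes unconditional. Let $\Omega_1(G)$ be the subgroup generated by the elements of order $p$.

**Corollary 2.** *Let $p$ divide $|G|$, and put $S_G=\Omega_1(G)/O_{p'}(\Omega_1(G))$. Then $\pi_1(\mathcal A_p(G))$ is the free product of $\pi_1(\mathcal A_p(S_G))$ and a free group. It is free unless $S_G$ is almost simple. In particular, it is free if $G$ is $p$-solvable.*

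Theorem A rests on a sharp spectral inequality for coprime actions of rank two (§3). A variant of Garland's method [G] transfers this inequality to all ranks (§4). The idea that spectral thresholds on subspace posets need not deteriorate with the dimension appears in [KT]. The classification of finite simple groups is used only to describe coprime automorphisms, in §2.2.

## 2. Preliminaries

### 2.1. Topology

Call $(K,A)$ *spherical* if $X(K,A)$ is $(r-2)$-connected. This is automatic for $r\le1$. We use the following standard facts; see [Q] and [A2].

**(F1)** Every chain in $X$ is $K$-conjugate to a unique chain in $\mathcal A_p(A)$. The stabilizer in $K$ of $B\le A$ is $C_K(B)$, and $X_{>B}\cong X(C_K(B),A/B)$. Intervals below an element are Tits buildings. Hence $X$ is homotopy Cohen–Macaulay exactly when all the pairs $(C_K(B),A/B)$ are spherical. The same holds over $\mathbb Q$.

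**(F2)** If $N\trianglelefteq K$ is $A$-invariant, then $C_{K/N}(B)=C_K(B)N/N$. If $r\ge2$, then $K=\langle C_K(B):1\ne B\le A\rangle$, so $X$ is connected.

**(F3)** The pair $(K,A)$ is spherical if $K$ is solvable. It is also spherical if the action is not faithful, because $X$ is then contractible.

The next two lemmas are versions of Quillen's fibre arguments. A map is *$d$-connected* if it induces isomorphisms on homotopy groups below degree $d$ and a surjection in degree $d$.

**Lemma 2.1.** *Let $f:P\to Q$ be a map of finite posets. If $f^{-1}(Q_{\le q})*Q_{>q}$ is $(d-1)$-connected for every $q$, then $f$ is $d$-connected. The same holds for rational homology.*

*Proof.* Order $P\sqcup Q$ by adding the relations $x<q$ whenever $f(x)\le q$. This poset deformation retracts to $Q$. Build it from $P$ by adding the elements of $Q$ from the top down. Adding $q$ attaches a cone along the stated join. ∎

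**Lemma 2.2.**

(a) *Let $H<A$ have index $p$. If $X_{>E}$ is $(d-1)$-connected for every $E\in X$ of order $p$, then $X(K,H)\to X$ is $d$-connected. The same holds for rational homology.*

(b) *Let $N\trianglelefteq K$ be $A$-invariant. If $(N,B)$ and $(C_{K/N}(B),A/B)$ are spherical for all $B\le A$, then $(K,A)$ is spherical.*

*Proof.* (a) The fibre below $E$ is $\mathcal A_p(E\cap KH)$. It is contractible unless $E$ has order $p$ and lies outside $KH$, in which case it is empty. Apply Lemma 2.1.

(b) The fibre of $X\to X(K/N,A)$ below $B$ is $X(N,B)$. Its join with $X(C_{K/N}(B),A/B)$ is $(r-2)$-connected. So the map is $(r-1)$-connected, and its target is $(r-2)$-connected. ∎

### 2.2. Chief factors

Suppose that $r\ge2$, that the action is faithful, and that $K$ is a minimal normal subgroup of $K\rtimes A$. Then $K$ is nonabelian, because an abelian group with a faithful irreducible module is cyclic.

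Let $L$ be a simple factor of $K$, and write $A=A_0\times A_1$ with $A_0=N_A(L)$. Then
$$K=L^{A_1},$$
the group of functions $A_1\to L$. The group $A_1$ acts by translation, and $A_0$ acts on the values, faithfully on $L$.

By the classification, if $p$ divides $|\operatorname{Aut}L|$ but not $|L|$, then $L$ is of Lie type, and the Sylow $p$-subgroups of $\operatorname{Aut}L$ are cyclic groups of field automorphisms ([GLS, §2.5]; see also [Sm, Theorem 8.2.12]). This leaves two cases:

- the **regular case**, where $A_0=1$;
- the **twisted case**, where $A_0=\langle\phi\rangle$ for a field automorphism $\phi$ of order $p$.

In the twisted case $p$ is odd, and $L$ is a Suzuki group if $p=3$.

For $g\in L$ and $S\subseteq A_1$, let $g_S\in K$ be the function equal to $g$ on $S$ and to $1$ elsewhere. Write $g_a=g_{\{a\}}$. For $M\le L$, put $M_S=\{g_S:g\in M\}$, and let $M^S$ be the group of $M$-valued functions supported on $S$.

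**Lemma 2.3.** *In the twisted case, $L$ has a $\phi$-invariant Borel subgroup $UT$, with $\phi$-invariant unipotent radical $U$ and torus $T$, such that:*

(i) *$L=\langle U,U^w\rangle$ for some $w\in C_L(\phi)$.*

(ii) *There is a series $1=Y_0<\dots<Y_m=U$ of normal subgroups of $UT\langle\phi\rangle$ in which each factor is the additive group of a finite field $F$. On this factor, $\phi$ acts as a field automorphism of order $p$, with fixed field $F_0$, and $T$ acts by multiplication through a subgroup $D\le F^\times$ with $DF_0^\times=F^\times$.*

*Proof.* We may write $L$ as the central quotient of $\mathbf G^{\sigma^p}$, where $\mathbf G$ is a simply connected simple algebraic group and $\sigma$ is a Steinberg endomorphism inducing $\phi$. Take a $\sigma$-stable maximal torus $\mathbf T$ in a $\sigma$-stable Borel subgroup $\mathbf{UT}$.

The coset of $T$ representing the longest Weyl element is $\phi$-invariant and has size prime to $p$. It therefore contains a fixed point $w$, which proves (i).

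The $\sigma$-orbits of positive roots have length $d\le3$, prime to $p$. Refine the lower central series of $\mathbf U$ so that each factor is the product of the root groups in a single orbit $\{\alpha_1,\dots,\alpha_d\}$. By Lang's theorem, taking $\sigma^p$-fixed points gives a series of $U$ whose factors are the fixed points of these products.

Normalize the first root group so that $\sigma^d$ acts by $u\mapsto u^s$. Projection to this root group identifies the finite factor with $F=\mathbb F_{s^p}$. Then $\phi$ generates $\operatorname{Gal}(F/\mathbb F_s)$, and $T$ acts through $\alpha_1$.

By Lang's theorem again, $|F^\times:D|$ divides the number of components of $\bigcap_i\ker\alpha_i$. That number divides $\det\langle\alpha_i,\alpha_j^\vee\rangle\in\{1,2,3,4,8\}$. So the cyclic group $F^\times/D$ has no nontrivial automorphism of odd order, and $\phi$ acts trivially on it. Its order is prime to $p$: if $p=3$, then $|F|$ is an odd power of 2. The norm $F^\times\to F_0^\times$ thus induces the bijection $y\mapsto y^p$ of $F^\times/D$. Hence $DF_0^\times=F^\times$. ∎

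## 3. A spectral inequality

Given a finite-dimensional unitary representation of $K$ and a subgroup $M\le K$, let $e_M$ be the orthogonal projection onto the $M$-fixed vectors.

**Proposition 3.1.** *Let $r=2$, and let $B_0,\dots,B_p$ be the subgroups of order $p$ in $A$. In every finite-dimensional unitary representation $V$ of $K$,*
$$\sum_{i=0}^p\big(1-e_{C_K(B_i)}\big)\ \ge\ 1-e_K.$$
*Equivalently, $\sum_i e_{C_K(B_i)}\le p$ on $(V^K)^\perp$.*

The constant is sharp. Equality holds when one $B_i$ acts trivially and the others act without fixed points.

*Proof.* We use induction on $|K|$. If the action is not faithful, then some $C_K(B_i)$ equals $K$, and the inequality is clear.

Suppose that $N$ is a proper nontrivial $A$-invariant normal subgroup of $K$. On $V^N$, use induction for $K/N$ together with (F2). On $(V^N)^\perp$, use induction for $N$ together with $e_{C_K(B_i)}\le e_{C_N(B_i)}$.

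We may therefore assume that $K=L^{A_1}$ as in §2.2, and that $V=\bigotimes_xV_x$ is irreducible and nontrivial. Choose $a$ with $V_a$ nontrivial. Let $\chi$ be its character and $d\ge2$ its degree.

We need two observations. First, if orthogonal projections $e_1,\dots,e_n$ satisfy $\|e_ie_j\|\le c$ for $i\ne j$, then
$$\Big\|\sum e_i\Big\|\le1+(n-1)c.\tag{1}$$
This follows by expanding $\|\sum v_i\|^2$ for $v_i\in\operatorname{im}e_i$.

Second, if $M\le K$ projects onto the $a$-th factor, then
$$e_M\,g_a\,e_M=\frac{\chi(g)}d\,e_M\qquad(g\in L).\tag{2}$$
Indeed, the left side is unchanged when $g$ is conjugated in $L$. Average over the conjugates and apply Schur's lemma.

**The regular case.** For $i\ne j$, let $c=a+B_i$ and $c'=a+B_j$. These lines meet only in $a$. Put $e=e_{L_c}$ and $e'=e_{L_{c'}}$. By (2),
$$ee'e=\frac1{d^2}\,e\cdot\frac d{|L|}\sum_{g\in L}\chi(g)\,g_{c'\setminus\{a\}}.$$
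The last factor is an isotypic projection, so $\|ee'\|\le1/d\le1/2$. Since $L_c\le C_K(B_i)$ and $L_{c'}\le C_K(B_j)$, inequality (1) gives
$$\Big\|\sum_ie_{C_K(B_i)}\Big\|\le1+p/2\le p.$$

**The twisted case.** Here $A_1=\mathbb F_p$. For a $\phi$-invariant subgroup $M\le L$ and $j\in\mathbb F_p$, put
$$M[j]=\{(\phi^{jx}(g))_{x\in\mathbb F_p}:g\in M\}.$$
The $p$ centralizers other than $C_K(\phi)$ are the groups $L[j]$. It suffices to prove that $\|\sum_je_{L[j]}\|\le p-1$. Put
$$\theta=\frac{2^{p-1}-1}{2^p-1},\qquad \delta=\frac{\dim V_a^U}{d}.$$

Let $v$ and $v'$ be unit vectors fixed by $L[i]$ and $L[j]$ respectively, where $i\neq j$. Let $f_k$ be the projection onto the vectors fixed by $Y_k^{A_1}$, with $Y_k$ as in Lemma 2.3. The projections $1=f_0\ge\dots\ge f_m$ commute with $(UT)^{A_1}$. By (2),
$$\|f_mv\|^2\le\|e_{U_a}v\|^2=\delta,$$
and likewise for $v'$.

Put $v_k=(f_{k-1}-f_k)v$ and $v'_k=(f_{k-1}-f_k)v'$. We claim that
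$$|\langle v_k,v_k'\rangle|\le\theta\,\|v_k\|\,\|v'_k\|.\tag{3}$$

On $(f_{k-1}-f_k)V$, the group $Y_k^{A_1}$ acts through $F^p$ with no nonzero fixed vector, where $F=Y_k/Y_{k-1}$. Fix a nontrivial $\phi$-invariant additive character $\psi$ of $F$. The characters that occur have the form $u\mapsto\psi(\sum_x\lambda_xu_x)$ with $0\ne\lambda\in F^p$. Those trivial on $Y_k[j]$ form the set
$$\Lambda_j=\Big\{\lambda:\sum_x\phi^{-jx}(\lambda_x)=0\Big\}.$$
So $v_k$ is supported on the weights in $\Lambda_i$, and $v_k'$ on the weights in $\Lambda_j$.

The group $T[i]$ fixes $v_k$. It permutes the weights by $\lambda\mapsto(\phi^{ix}(y)\lambda_x)_x$, for $y\in D$. The image of $\lambda$ lies in $\Lambda_j$ exactly when
$$\sum_x\phi^{(i-j)x}(y)\,\phi^{-jx}(\lambda_x)=0.$$
By linear independence of field automorphisms, the solutions $y\in F$ form a proper $F_0$-subspace. Since $DF_0^\times=F^\times$, the proportion of solutions in $D$ equals their proportion in $F^\times$. With $s=|F_0|$, this is at most $(s^{p-1}-1)/(s^p-1)\le\theta$.

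The projection of $v_k$ to the weights in $\Lambda_j$ therefore has squared norm at most $\theta\|v_k\|^2$. The symmetric statement holds for $v'_k$. Only weights in $\Lambda_i\cap\Lambda_j$ contribute to the inner product, so (3) follows.

Summing (3) over $k$ and applying Cauchy–Schwarz gives
$$|\langle v,v'\rangle|\le\theta+(1-\theta)\|f_mv\|\,\|f_mv'\|\le\theta+(1-\theta)\delta.$$
By (1), it remains to check that
$$(p-1)(1-\theta)(1-\delta)\ge1.$$

We have $\theta<1/2$. We also have $\delta\le1/2$, because $V_a^U\cap V_a^{U^w}=0$ by Lemma 2.3(i). This settles $p\ge5$.

If $p=3$, then $\theta=3/7$ and $L=Sz(q)$ with $q\ge8$. If $V_a^U\ne0$, then $V_a$ is the Steinberg representation or an irreducible principal series representation, so $d\ge q^2$ and $\dim V_a^U\le2$ [Su]. Thus $\delta\le1/32$, and $2\cdot\frac47\cdot\frac{31}{32}>1$. ∎

## 4. Proof of Theorem A

We prove by induction on $r$, for all $K$, that $\tilde H_i(X;\mathbb Q)=0$ for $i\le r-2$. Let $r\ge2$. Lemma 2.2(a) and induction give this for $i\le r-3$. It remains to prove that $\tilde H^{r-2}(X;\mathbb R)=0$.

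**A cochain model.** Call a subgroup of order $p$ in $K\rtimes A$ a *point*. Let $\Delta$ be the complex whose simplices are the sets of pairwise commuting points. Sending a simplex to its span gives a homotopy equivalence $\Delta\simeq X$, because the lower fibres are full simplices.

For the same reason, the subcomplex $\Delta'$ of simplices whose span has rank at most $r-2$ is equivalent to a poset of dimension $r-3$. Hence $\tilde H^{r-2}(\Delta')=0$.

We use augmented real cochains, regarded as alternating functions on tuples of commuting points. A tuple is *dependent* if its span has rank smaller than its length. Call an $(r-2)$-cochain *admissible* if it vanishes on all dependent $(r-1)$-tuples, that is, on $\Delta'$. By the preceding paragraph, every class in $\tilde H^{r-2}(\Delta)$ has an admissible representative.

A subgroup $E\in X$ of rank $k$ has $[k]=(p^k-1)/(p-1)$ points, which form a full simplex. Let $\langle\ ,\ \rangle_E$ be the standard inner product on its cochains. The adjoint of the coboundary $d$ is
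$$\partial_Eu(\tau)=\sum_{x\le E}u(x,\tau),$$
where $x$ runs over points, and $d\partial_E+\partial_Ed=[k]$. So every cocycle $u$ satisfies
$$d\partial_Eu=[k]\,u|_E,\qquad\|\partial_Eu\|_E^2=[k]\,\|u\|_E^2.\tag{4}$$

Define $\langle u,v\rangle=\sum_S\langle u,v\rangle_S$, where $S$ runs over the Sylow $p$-subgroups of $K\rtimes A$. Fix a cohomology class, and let $u$ be its admissible representative of least norm. We show that $u=0$.

**Step 1: the local averages vanish.** For an $(r-2)$-tuple $\tau$, let $w(\tau)$ be the average of $\partial_Su(\tau)$ over the Sylow subgroups $S$ containing $\tau$. Let $m(\tau)>0$ be the number of these subgroups.

We claim that $dw$ is admissible. Let $\sigma$ be a dependent $(r-1)$-tuple with span $C$. Each facet $\tau$ of $\sigma$ either spans $C$ or is dependent. In the second case $\partial_Su(\tau)=0$ for every $S$ containing $\tau$. So in both cases $w(\tau)$ is the average of $\partial_Su(\tau)$ over $S\ge C$. By (4), $dw(\sigma)=[r]\,u(\sigma)=0$.

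The minimality of $u$ now gives
$$0=\langle u,dw\rangle=\sum_S\langle\partial_Su,w\rangle_S=\sum_\tau m(\tau)w(\tau)^2.$$
Hence $w=0$.

**Step 2: the local inequality.** Let $\tau$ be an independent $(r-2)$-tuple with span $C$. After conjugation we may assume $C\le A$. The group $J=C_K(C)$ acts transitively on the Sylow subgroups containing $C$.

Let $H_0,\dots,H_p$ be the hyperplanes of $A$ containing $C$. Define functions on $J$ by
$$f_i(k)=\partial_{kH_ik^{-1}}u(\tau),\qquad f=\sum_if_i.$$
Each $f_i$ is right invariant under $C_J(H_i)$. Points of $C$ contribute nothing to these sums, so $f(k)=\partial_{kAk^{-1}}u(\tau)$. By Step 1, $f$ has mean zero.

Apply Proposition 3.1 to $(J,A/C)$ and the right regular representation. With $e_i=e_{C_J(H_i)}$, we obtain
$$\|f\|^2=\sum_i\langle e_if,f_i\rangle\le\sqrt p\,\|f\|\Big(\sum_i\|f_i\|^2\Big)^{1/2}.$$
Therefore
$$\sum_{S\ge C}\partial_Su(\tau)^2\le p\sum_{S\ge C}\ \sum_{C<H<S}\partial_Hu(\tau)^2.\tag{5}$$

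**Step 3: summation.** Sum (5) over $\tau$ and apply (4). Every independent $(r-1)$-tuple in $S$ lies in exactly one hyperplane $H$ of $S$, so
$$[r]\,\|u\|^2=\sum_S\|\partial_Su\|_S^2\le p\sum_S\sum_H\|\partial_Hu\|_H^2=p\,[r-1]\,\|u\|^2.$$
Since $[r]=p[r-1]+1$, we conclude that $u=0$.

By (F1), $X$ is Cohen–Macaulay over $\mathbb Q$. The value of $\beta(K,A)$ follows from Hall's formula, valid for every finite group $G$:
$$-\tilde\chi(\mathcal A_p(G))=\sum_{E\in\mathcal A_p(G)\cup\{1\}}\mu(E).\tag{6}$$
This proves Theorem A. ∎

*Proof of Corollary 1.* We use the homological fibre theorem of [BWW]. It states that if each $f^{-1}(Q_{\le q})$ has no reduced rational homology in degrees up to $\dim f^{-1}(Q_{<q})$, then
$$\tilde H_*(P;\mathbb Q)\cong\tilde H_*(Q;\mathbb Q)\oplus\bigoplus_q\tilde H_*\big(f^{-1}(Q_{\le q})*Q_{>q};\mathbb Q\big).$$
For the map $\mathcal A_p(G)\to\mathcal A_p(G/N)$, the fibre below $\bar E$ is $X(N,E)$, and the strict fibre has dimension $\operatorname{rk}E-2$. So Theorem A supplies the hypothesis. ∎

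## 5. Proof of Theorem B

By Lemma 2.2(a) with $d=1$, it suffices to treat $r=3$. By Lemma 2.2(b), (F2), (F3) and induction on $|K|$, we may assume that $K=L^{A_1}$ as in §2.2. The dimension $s$ of $A_1$ is 3 in the regular case and 2 in the twisted case.

Let $\tilde K$ be the colimit of the groups $C_K(B)$, for $1\ne B\le A$, along their inclusions. The action of $K$ on $X$ has the contractible strict fundamental domain $\mathcal A_p(A)$. By Tits' lemma [BH, Chapter II.12], $X$ is simply connected if and only if $\tilde K\to K$ is an isomorphism.

In the regular case, let $\mathcal M$ be the family of cyclic subgroups of $L$. In the twisted case, let $\mathcal M=\{U,C_L(\phi)\}$. In both cases the members of $\mathcal M$ are $A_0$-invariant and generate $L$.

For $M\in\mathcal M$, the pair $(M^{A_1},A)$ is spherical by (F3). Tits' lemma therefore gives a homomorphism
$$\iota_M:M^{A_1}\to\tilde K$$
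which agrees with the canonical map on each $C_{M^{A_1}}(B)$, for $B\ne 1$.

For distinct $x,y\in A_1$, let $\ell$ be the affine line through them. Counting affine hyperplanes $P$ of $A_1$ gives the identity of indicator functions
$$p^{s-1}\,1_{\{y\}}=\sum_{P\cap\ell=\{y\}}1_P-\sum_{P\cap\ell=\emptyset}1_P.\tag{7}$$
Indeed, $y$ lies on $p^{s-1}$ hyperplanes of the first kind, and a point off $\ell$ lies on $p^{s-2}$ hyperplanes of each kind. None of the hyperplanes in (7) contains $x$.

**Step 1.** *Let $M,M'\in\mathcal M$, $g\in M$, $h\in M'$ and $x\ne y$. Then $\iota_M(g_x)$ commutes with $\iota_{M'}(h_y)$.*

This is clear if $M=M'$. Otherwise, by symmetry, we may assume that $A_0$ centralizes $M'$.

Let $P$ be an affine hyperplane not containing $x$, and let $P'$ be the parallel hyperplane through $x$. The stabilizer $H$ of $P$ in $A$ has rank 2, and $h_P\in C_K(H)$. By (F2), the $H$-invariant group $M^{P'}$ is generated by the subgroups $C_{M^{P'}}(B)$ with $1\ne B\le H$. Each of these commutes with $h_P$ inside $C_K(B)$, so their images commute in $\tilde K$.

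Thus $\iota_M(g_x)$ commutes with $\iota_{M'}(h_P)$ whenever $x\notin P$. By (7), it commutes with $\iota_{M'}(h_y)^{p^{s-1}}$. Since $h$ has order prime to $p$, Step 1 follows.

**Step 2.** Let $\Gamma$ be the free product of the members of $\mathcal M$, with its induced $A_0$-action, and put $N=\ker(\Gamma\to L)$. By Step 1, the maps $\iota_M$ combine to a homomorphism
$$\iota:\Gamma^{A_1}\to\tilde K$$
lifting the natural map $\Gamma^{A_1}\to K$.

Let $B\le A$ have order $p$, with $B\ne A_0$. Its orbits on $A_1$ are lines. The group $C_{\Gamma^{A_1}}(B)$ is a product of possibly twisted diagonal copies of $\Gamma$, one for each of these lines. It is therefore generated by the groups $C_{M^{A_1}}(B)$. Hence the restriction of $\iota$ to it is the composite
$$C_{\Gamma^{A_1}}(B)\twoheadrightarrow C_K(B)\to\tilde K.$$
In the twisted case, the remaining centralizer $C_K(A_0)$ is itself of the form $M^{A_1}$. It follows that $\iota$ is surjective. Taking $B\le A_1$, we also see that $\iota(\nu_c)=1$ for every $\nu\in N$ and every affine line $c$.

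For $x\in c$ and $\gamma\in\Gamma$ we have $[\nu_c,\gamma_x]=[\nu_x,\gamma_x]$. So $\iota(\nu_x)$ is central, and
$$Z=\ker(\tilde K\to K)=\iota(N^{A_1})$$
is a central subgroup.

The function $x\mapsto\iota(\nu_x)$ has trivial product on every line, hence on every hyperplane. By (7), $Z$ has exponent dividing $p^{s-1}$. It has finite index in a finitely generated group, so it is a finite $p$-group. By Schur–Zassenhaus, $\tilde K\cong Z\times K$. But $\tilde K$ is generated by $p'$-elements, so $Z=1$. ∎

In the regular case, this argument uses neither the simplicity of $L$ nor the classification.

## 6. Proof of Theorem C

**Proposition 6.1.** *For every finite $p'$-group $L$, the pair $(L^A,A)$, with the translation action, is spherical.*

*Proof.* Put $K=L^A$. We use induction on $r$, for all $L$ at once. The cases $r\le3$ are covered by (F2) and §5, so let $r\ge4$.

We have $C_K(B)=L^{A/B}$, and $K\cong(L^p)^H$ as an $H$-group for each hyperplane $H$. By induction and Lemma 2.2(a), $X$ is $(r-3)$-connected. By the Hurewicz theorem, it remains to show that $R=H_{r-2}(X;\mathbb Z)$ vanishes.

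**Step 1: $K$ acts trivially on $R$.** Let $g\in K$ be supported at a single point of $A$. Every $E\in X$ permutes the factors of $K$ freely. The $E$-conjugates of $g$ therefore lie in distinct factors and generate an abelian $p'$-group. By (F3), $\mathcal A_p(\langle g,E\rangle)$ is $(\operatorname{rk}E-2)$-connected.

Consider the poset
$$\hat X=\{(E,F)\in X\times X:F\le\langle g,E\rangle\},$$
with its two projections $q_1,q_2:\hat X\to X$. The map $(E',F)\mapsto(E,F)$ deformation retracts $q_1^{-1}(X_{\le E})$ onto a copy of $\mathcal A_p(\langle g,E\rangle)$. By induction, $X_{>E}$ is $(r-\operatorname{rk}E-2)$-connected. Lemma 2.1 shows that $q_1$ is $(r-1)$-connected, so it is an isomorphism on $H_{r-2}$.

The maps $E\mapsto(E,E)$ and $E\mapsto(E,gEg^{-1})$ are both sections of $q_1$. They therefore agree on $H_{r-2}$. Composing with $q_2$ shows that $g$ acts trivially on $R$. Such elements generate $K$.

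**Step 2: the coinvariants vanish.** Let $k$ be a finite prime field. For a finite-dimensional $\mathbb F_p$-space $W$, put
$$\Phi_j(W)=H_j(L^{W^*};k).$$
This is a covariant functor of $W$. We claim that there are decompositions
$$\Phi_j(W)=\bigoplus_{W'\le W,\ \dim W'\le j}M_j(W'),\tag{8}$$
compatible with inclusions of subspaces.

If $k=\mathbb F_p$, this is clear, because $\Phi_0=k$ and $\Phi_j=0$ for $j>0$. Otherwise we use Kuhn's theorem [Ku, Theorem 1.1 and §2]. Every functor from finite-dimensional $\mathbb F_p$-spaces to $k$-spaces, when restricted to injective maps, has the form
$$W\mapsto\bigoplus_nk[\operatorname{Inj}(\mathbb F_p^n,W)]\otimes_{k\mathrm{GL}_n(\mathbb F_p)}M_n.$$
This gives (8) without the bound on $\dim W'$. By the Künneth formula, $\dim\Phi_j(W)=O(|W|^j)$. The number of $n$-dimensional subspaces of $W$ grows like $|W|^n$, so $M_n=0$ for $n>j$. This proves (8).

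Let $X_{hK}$ be the Borel construction. Identify $B\in\mathcal A_p(A)$ with the proper subspace $W=B^\perp$ of $A^*$, so that $C_K(B)=L^{W^*}$. The isotropy spectral sequence is
$$E^1_{s,j}=\bigoplus_{W_0<\dots<W_s<A^*}\Phi_j(W_0)\ \Longrightarrow\ H_{s+j}(X_{hK};k).$$

For $j\le r-1$, formula (8) splits row $j$ into the complexes
$$M_j(W')\otimes C_*(\{W:W'\le W<A^*\}).$$
Each of these posets has least element $W'$. So in this range $E^2_{s,j}=0$ for $s>0$, and $E^2_{0,j}=H_j(K;k)$. It follows that $H_j(X_{hK};k)\to H_j(K;k)$ is an isomorphism for $j\le r-1$.

The fibration $X\to X_{hK}\to BK$ gives the following exact sequence, with coefficients in $k$:
$$H_{r-1}(X_{hK})\to H_{r-1}(K)\to(R\otimes k)_K\to H_{r-2}(X_{hK})\to H_{r-2}(K).$$
Hence $(R\otimes k)_K=0$. By Step 1, $R\otimes k=0$ for every $k$. Since $R$ is finitely generated, $R=0$. ∎

*Proof of Theorem C.* Call a $p'$-group $M$ with $A$-action *good* if $(C_M(B),B'/B)$ is spherical for all $B\le B'\le A$. By Lemma 2.2(b) and (F2), an extension of good groups is good. By (F1), it suffices to show that every non-exceptional chief factor $M$ within $K$ is good.

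Abelian factors are good by (F3). For $M=L^m$ nonabelian, (F3) lets us assume that $B'/B$ acts faithfully on $C_M(B)$. Put $A_0=N_A(L)$.

If $A_0$ centralizes $L$, then $C_M(B)=L^{A/A_0B}$, and $B'/B$ acts freely on the index set. Thus $C_M(B)\cong(L^n)^{B'/B}$ for some $n$, and Proposition 6.1 applies.

Otherwise $m\le p^2$, so $A/C_A(M)$ has rank at most 3 by §2.2. Then $B'/B$ has rank at most 3, and (F2) or Theorem B applies. ∎

## 7. Proof of Theorem D

Put $\varepsilon(G)=-\tilde\chi(\mathcal A_p(G))$. This is multiplicative on direct products [Q, Proposition 2.6].

Suppose that $G=G_0\rtimes\langle\alpha\rangle$ with $\alpha$ of order $p$. An elementary abelian subgroup $E\not\le G_0$ of rank $k+1$ can be written as $(E\cap G_0)\times Z$ in $p^k$ ways, and $\mu(E)=-p^k\mu(E\cap G_0)$. So (6) gives
$$\varepsilon(G)=\varepsilon(G_0)-\sum_Z\varepsilon(C_{G_0}(Z)),\tag{9}$$
where $Z$ runs over the subgroups of order $p$ not contained in $G_0$.

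**Building blocks.** Let $m=1+pu$ be prime, and let $n$ be either 1 or a prime congruent to 1 modulo $p$. Fix a faithful action of $\mathbb F_p$ on $C_m$, and also on $C_n$ if $n>1$. Define
$$J(m,n)=(C_m^{\,p}\times C_n)\rtimes\mathbb F_p^{\,p}.$$
Here $\mathbb F_p^{\,p}$ acts on the $i$-th copy of $C_m$ through its $i$-th coordinate, and on $C_n$ through the sum of its coordinates.

These $p+1$ linear forms $\lambda_t$ have the property that any $p$ of them are independent. Let $m_t$ be the order of the cyclic factor corresponding to $\lambda_t$. By (6),
$$\varepsilon(J(m,n))=\sum_{B\le\mathbb F_p^p}\mu(B)\prod_t\big(m_t+(1-m_t)\,1_{B\le\ker\lambda_t}\big).$$
Expand the product, and use $\sum_{B\le W}\mu(B)=0$ for $W\ne0$. Only the sets of at least $p$ forms contribute, which gives
$$\varepsilon(J(m,n))=(1-m)^{p-1}\big(1-m+pm(1-n)\big).$$

Let $\alpha$ act on $J(m,n)$ by permuting the $p$ coordinates cyclically and centralizing $C_n$. Its centralizer is $(C_m\rtimes C_p)\times C_n$. This subgroup has index $(pm)^{p-1}$, and its value of $\varepsilon$ is $1-m$. Define
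$$\rho(m,n)=\frac{\varepsilon(J(m,n))}{(pm)^{p-1}(1-m)}=(-1)^{p-1}\,\frac{u^{p-2}\big(u+m(n-1)\big)}{m^{p-1}}.$$

**The criterion.** Let $N$ be an abelian $p'$-group on which $\alpha$ acts without nontrivial fixed points. Put
$$G_0=N\times\prod_iJ(m_i,n_i),\qquad G=G_0\rtimes\langle\alpha\rangle,$$
with at least one factor $J(m_i,n_i)$. The group $G$ is solvable. A Sylow $p$-subgroup acts faithfully on its abelian normal $p$-complement, so $O_p(G)=1$.

This Sylow subgroup is the semidirect product of a free $\mathbb F_p\langle\alpha\rangle$-module with $\langle\alpha\rangle$. The first cohomology of a free module vanishes, so all the subgroups $Z$ in (9) are conjugate to $\langle\alpha\rangle$. There are $|G_0:C_{G_0}(\alpha)|$ of them. Therefore
$$\varepsilon(G)=0\quad\Longleftrightarrow\quad\prod_i\rho(m_i,n_i)=|N|.\tag{10}$$

**An example for $p=2$.** We have $\rho(3,3)=-7/3$ and $\rho(7,1)=-3/7$. Take $N=1$. Then
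$$G=\big(J(3,3)\times J(7,1)\big)\rtimes C_2$$
has order $108\cdot196\cdot2=42336$. Formula (9) reads
$$\varepsilon(G)=28\cdot36-84\cdot12=0.$$

**Examples for every $p$.** By Dirichlet's theorem, choose primes $m_i=1+pu_i$, for $i=1,2$, with $u_i\equiv1\pmod p$ and $m_2\equiv1\pmod{m_1}$. Then $0<m_1-u_1<m_2$ and $m_2-u_2\equiv1\pmod{m_1}$. Dirichlet's theorem therefore also gives primes $n_1,n_2\equiv1\pmod p$ with
$$m_1n_1\equiv m_1-u_1\pmod{m_2^{p-1}},\qquad m_2n_2\equiv m_2-u_2\pmod{m_1^{p-1}}.$$

With these choices, $d=\rho(m_1,n_1)\rho(m_2,n_2)$ is a positive integer prime to $p$. Take $p-1$ copies of each of $J(m_1,n_1)$ and $J(m_2,n_2)$. Take $N=\mathbb Z[\zeta_p]/(d)$, with $\alpha$ acting as multiplication by $\zeta_p$. Then $|N|=d^{p-1}$, and $\alpha$ has no nonzero fixed point on $N$. So (10) holds. There are infinitely many choices of $m_1$, which proves Theorem D. ∎
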